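\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Nearly K\"ahler manifolds of cohomogeneity one up to isometry]
{$6$-dimensional nearly K\"ahler manifolds of cohomogeneity one:\\
the classification up to isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to homothety, there are exactly five compact, simply connected, strict nearly K\"ahler $6$-manifolds with an isometric action of cohomogeneity one. They are the homogeneous spaces $S^6$, $S^3\times S^3$, $\bC P^3$ and the two inhomogeneous examples of Foscolo and Haskins, as conjectured by these authors. We deduce the classification of the compact, simply connected, strict nearly K\"ahler $6$-manifolds whose isometry group has dimension at least five.
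\end{abstract}
\maketitle

\section{Introduction}

An almost Hermitian manifold $(M,g,J)$ is \emph{nearly K\"ahler} (NK for short) if the tensor $(X,Y)\mapsto(\nabla_XJ)Y$ is skew-symmetric. In dimension six, the NK manifolds that are not K\"ahler are called \emph{strict}. They are Einstein with positive scalar curvature (\cite{G}), so the complete ones are compact with finite fundamental group. They form one of the building blocks in Nagy's structure theory (\cite{N}), and they are the links of the Riemannian cones with holonomy contained in $\G_2$.

By Butruille's theorem (\cite{B}), the simply connected homogeneous examples are $S^6$, $S^3\times S^3$, $\bC P^3$ and $F_{1,2}=\SU_3/\T^2$, each with its $3$-symmetric structure. Podest\`a and Spiro (\cite{PS1,PS2}) began the study of cohomogeneity one. In the compact, simply connected case they determined the possible groups and orbit types, and from these the manifolds up to equivariant diffeomorphism. Their orbit types produce $S^6$, $S^3\times S^3$, $\bC P^3$ and also $S^2\times S^4$; the last one is absent from \cite[Thm.~1.1]{PS1} and is included in \cite{FH}. Foscolo and Haskins (\cite{FH}) then proved that each of $S^6$ and $S^3\times S^3$ carries at least one inhomogeneous NK structure of cohomogeneity one. On numerical evidence, they conjectured that there is only one on each of these manifolds, that $\bC P^3$ carries only its homogeneous structure, and that $S^2\times S^4$ carries none. Parts of this conjecture are recalled in the more recent papers \cite{S,CR}.

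Our main result proves the whole conjecture. It thus replaces the classification up to diffeomorphism by a classification of the NK structures themselves.

\begin{theo}\label{T1}
Let $(M,g,J)$ be a compact, simply connected, strict NK manifold of dimension six, on which a compact connected group of isometries acts with cohomogeneity one. After a constant rescaling of $g$, it is holomorphically isometric to exactly one of the following five manifolds:
\begin{itemize}
\item[a)] the homogeneous NK manifolds $S^6$, $S^3\times S^3$ and $\bC P^3$;
\item[b)] the inhomogeneous $S^6$ of Foscolo and Haskins;
\item[c)] the inhomogeneous $S^3\times S^3$ of Foscolo and Haskins.
\end{itemize}
In particular, the structures in {\rm b)} and {\rm c)} are unique, every strict NK structure of cohomogeneity one on $\bC P^3$ is homogeneous, and $S^2\times S^4$ has no such structure.
\end{theo}

As a consequence we get a classification that makes no assumption on the orbits.

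\begin{theo}\label{T2}
Up to rescaling and holomorphic isometry, there are exactly six compact, simply connected, strict NK $6$-manifolds whose isometry group has dimension at least five. They are $F_{1,2}$ and the manifolds of Theorem \ref{T1}.
\end{theo}

The existence of b) and c) is the main theorem of \cite{FH}, and we use it as it stands. From the same paper come the system of ODE we start with, the two one-parameter families of solutions that close up on a singular orbit (one of which was found in \cite{PS2}), and the plan of matching two such solutions along a distinguished principal orbit. The new ingredient is a change of variables that turns the system into a damped oscillator in the plane, namely
\[
\frac{d\chi}{dx}=-\frac{3\tanh\phi}{1+2\tanh^2\phi}\,,\qquad
\frac{d\phi}{dx}=\frac{3(\tanh\chi+2\tanh x\tanh\phi)}{1+2\tanh^2\phi}\,.
\]
The linearization of this oscillator preserves a field of cones. It follows that, at $x=0$, a suitable radius increases and a suitable angle decreases along each of the two families. Together with a bound on the angle, this leaves room for only five matchings. No numerical computation is involved.

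Section 2 collects the results we quote and two elementary facts on ODE. Theorem \ref{T1} is proved in Section 3 and Theorem \ref{T2} in Section 4.

From now on, strict NK metrics are normalized to have scalar curvature $30$, \emph{isomorphic} means holomorphically isometric, and $\omega=g(J\cdot,\cdot)$ is the K\"ahler form.

\section{Preliminaries}

\subsection{NK manifolds of cohomogeneity one}\label{prelim1}
Let $(M,g,J)$ be as in Theorem \ref{T1}. If $g$ has constant curvature, the cone over $M$ is flat and $J$ is induced by a constant $\G_2$-form on Euclidean $\bR^7$. Then $M$ is isomorphic to the standard $S^6$, on which $\SU_2\times\SU_2$ acts by automorphisms with cohomogeneity one, through $\SO_4\subset\G_2$. Otherwise, every connected group of isometries preserves $J$ (\cite[Prop.~3.1]{MNS}), and the group in Theorem \ref{T1} is locally isomorphic to $\SU_2\times\SU_2$ (\cite[\S3 and Thm.~1.2]{PS1}).

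We may therefore assume that $G=\SU_2\times\SU_2$ acts on $M$ by automorphisms with cohomogeneity one. By \cite[\S3]{PS1}, the principal isotropy subgroup is conjugate to $K=\T^1_{\operatorname{diag}}$ and there are two singular orbits. Each of them is either an $S^2$, with isotropy $\T^1\times\SU_2$ or $\SU_2\times\T^1$, or an $S^3$, with isotropy conjugate to $(\SU_2)_{\operatorname{diag}}$.

Let $e_0,e_1,e_2$ be the standard basis of $\bR^3$, with the Lorentz product $\langle u,v\rangle=-u_0v_0+u_1v_1+u_2v_2$. The next statement summarizes what we need from \cite[\S\S2--4]{FH}; see in particular Propositions 3.9, 3.11 and Lemma 4.1 there, or the account in \cite[\S2]{S}. A dot denotes $d/dt$.

\begin{prop}[\cite{FH}]\label{FHprop}
There are invariant forms $\eta,\omega_0,\omega_1,\omega_2$ on $G/K$, independent of $M$, with the following properties.

\noindent{\rm(1)} The union $M_{\operatorname{reg}}$ of the principal orbits can be identified with $]0,T[\,\times G/K$, where $t\in\,]0,T[$ is the distance from a singular orbit, so that
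\[
\omega=\lambda(t)\,\eta\wedge dt+u_0(t)\,\omega_0+u_1(t)\,\omega_1+u_2(t)\,\omega_2 .
\]
Here $\lambda>0$ and, for suitable functions $\mu>0$ and $v=(v_0,v_1,v_2)$,
\begin{gather}
\dot u=2\lambda e_1-\frac3\lambda\,v,\qquad \dot v=4\lambda u+3\mu e_2,\label{FH1}\\
\langle u,u\rangle=v_1=\mu^2,\qquad \langle v,v\rangle=\lambda^2\mu^2,\qquad
\langle u,v\rangle=0,\qquad u_2=-\lambda\mu,\label{FH2}
\end{gather}
and $u_1v_2-u_2v_1>0$. The volume of the orbits is a constant multiple of $\lambda\mu^2$.

\noindent{\rm(2)} The substitutions that send $(\lambda,u_0,u_1,u_2,v_0,v_1,v_2)(t)$ to
\begin{gather}
(\lambda,-u_0,u_1,u_2,-v_0,v_1,v_2)(t),\label{S1}\\
(\lambda,-u_0,-u_1,u_2,v_0,v_1,-v_2)(T-t)\label{S2}
\end{gather}
give other such descriptions of the same NK manifold, possibly with the two factors of $G$ interchanged. The second one interchanges the singular orbits.

\noindent{\rm(3)} The functions $\lambda,u_i$ extend smoothly to $t=0$. After applying \eqref{S1} if necessary, the following holds.
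\begin{itemize}
\item[--] If the orbit at $t=0$ is $S^2$, then $\lambda$ is odd, $u$ is even, $u_2(0)=0$ and $u_1-u_0=\dot\lambda(0)t^2+O(t^4)$.
\item[--] If the orbit at $t=0$ is $S^3$, then $\lambda$ is even, $u$ is odd, $u_0+u_2=O(t^3)$ and $u_1=2\lambda(0)t+O(t^3)$.
\end{itemize}
\end{prop}

Near an orbit $S^j$, the volume $\lambda\mu^2$ vanishes to order exactly $5-j$. For $j=2$ we have $\mu^2=2\dot\lambda(0)u_1(0)t^2+O(t^4)$, and therefore
\begin{equation}\label{end2}
u_0(0)=u_1(0)>0,\qquad \lambda/t\ \text{ and }\ \mu/t\ \text{ are smooth and positive at }t=0 .
\end{equation}
For $j=3$ put $c=\lambda(0)$. Then $\mu^2=4c^2t^2+O(t^4)$, so that $c>0$ and $\mu$ is smooth and odd. By \eqref{FH1} and \eqref{FH2},
\begin{equation}\label{end3}
\mu=2ct+O(t^3),\qquad u_0=2c^2t+O(t^3),\qquad v_0=-\tfrac23c^3+O(t^2).
\end{equation}

The functions $\lambda,u$ on $]0,T[$ determine $M$ up to isomorphism. Indeed, $d\omega$ determines $J$ up to sign (see \cite[Thm.~2.2]{PS2}), and the sign is fixed by the positivity of $g=\omega(\cdot,J\cdot)$. Moreover, $M$ is the metric completion of $M_{\operatorname{reg}}$, as the singular orbits have codimension greater than one. So an isomorphism between regular parts extends to an isometry, which is smooth and, by continuity, holomorphic.

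\subsection{Two lemmas on ordinary differential equations}
The first lemma is the usual positivity principle for cooperative systems (see e.g. \cite{Sm}). All coefficients are assumed to be continuous.

\begin{lem}\label{pos}
{\rm(1)} If $f'\geq\alpha f$ and $f$ is positive at some time, it is positive at all later times.

\noindent{\rm(2)} Let $f_i'=\alpha_{i1}f_1+\alpha_{i2}f_2$, $i=1,2$, with $\alpha_{12},\alpha_{21}\geq0$. If $f_1,f_2$ are both positive at some time, they are positive at all later times.
\end{lem}

\begin{proof}
In (1), the function $f\exp(-\int\alpha)$ is non-decreasing. In (2), if $f_1f_2$ had a first later zero, we could apply (1) to both functions up to that time and obtain a contradiction.
\end{proof}

The second lemma is a standard statement on singular initial value problems (compare \cite{EW} and \cite[\S4]{FH}). We give the proof because we shall differentiate with respect to the parameter.

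\begin{lem}\label{sing}
Let $y_c\in\bR^2$ depend analytically on $c>0$, and let $\Phi(s,y)$ be an $\bR^2$-valued map, analytic near the points $(0,y_c)$. Assume that $\Phi(0,y_c)=0$ and that $\partial_y\Phi(0,y_c)$ has one zero and one negative eigenvalue. Then the equation $s\,\partial_sy=\Phi(s,y)$ has a solution $y(s,c)$ with $y(0,c)=y_c$, analytic in $(s,c)$ near $\{0\}\times\,]0,\infty[$. Every solution defined for small $s>0$ and of the form $y_c+O(s)$ agrees with it.
\end{lem}

\begin{proof}
Fix $c_o$ and put $L=\partial_y\Phi(0,y_{c_o})$. Since $L$ is diagonalizable with non-positive eigenvalues, there is a norm on $\bC^2$ with $\|r^{-L}\|\leq1$ for $0<r\leq1$. Write $\Phi(s,y_c+Z)=LZ+\cE(s,Z,c)$. On a complex neighborhood of $(0,0,c_o)$ we have $|\cE(s,0,c)|\leq C|s|$ and $\|\partial_Z\cE\|\leq\frac12$. The solutions with $Z=O(s)$ are the fixed points of
\[
Z\longmapsto\int_0^1r^{-L}\,\cE\big(rs,Z(rs),c\big)\,\frac{dr}r .
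\]
This map has Lipschitz constant at most $\frac12$ for the norm $\sup|Z/s|$, which gives uniqueness. It also preserves the closed ball of radius $2C$ in the space of holomorphic functions of $(s,c)$ on a small polydisc around $(0,c_o)$. Iterating from $Z=0$ gives the analytic solution.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Reduction to a planar system}
Let $(\lambda,u,v)$ be as in Proposition \ref{FHprop}. By \eqref{FH2}, the vectors
\[
n=\frac{(u_1v_2-u_2v_1,\ u_0v_2-u_2v_0,\ u_1v_0-u_0v_1)}{\lambda\mu^2},\qquad
X=\frac u\mu,\qquad Y=\frac v{\lambda\mu}
\]
form an orthonormal frame, with $\langle n,n\rangle=-1$ and $n_0>0$. This is the frame used in \cite{FH,S}. We put
\[
p=X_1,\qquad q=Y_1=\frac\mu\lambda,\qquad w=n_1,\qquad z=\frac{3n_2}\lambda,
\]
and we use the abbreviations
\[
\sigma=1-p^2,\qquad Q=\sigma+3w^2,\qquad N=1+w^2+\tfrac23pwz-\tfrac19\sigma z^2 .
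\]
A prime denotes the derivative with respect to a parameter $\tau$ with $dt=q\,d\tau$.

\begin{lem}\label{poly}
We have $q^2=\sigma+w^2=\lambda^2N$ and
\begin{equation}\label{sys}
p'=-Q,\qquad w'=-2pw-(\sigma+w^2)z,\qquad z'=6w-4pz-2wz^2 .
\end{equation}
The value of $(p,w,z)$ at a point determines the value of $(\lambda,u,v)$ there.
\end{lem}

\begin{proof}
We have $X_2=-\lambda$ and $X_iX_j+Y_iY_j-n_in_j=\delta_{ij}$ for $i,j\in\{1,2\}$. These three identities read
\[
p^2+q^2-w^2=1,\qquad qY_2=\lambda\big(p+\tfrac13wz\big),\qquad
\lambda^2\big(1-\tfrac19z^2\big)+Y_2^2=1 .
\]
Hence $q^2/\lambda^2=q^2(1-\frac19z^2)+(p+\frac13wz)^2=N$. So $(p,w,z)$ determines $q,\lambda,\mu$ and $X_i,Y_i,n_i$ for $i=1,2$. Then $n_0=(1+n_1^2+n_2^2)^{1/2}$, and $X_0,Y_0$ are fixed by orthogonality to $n$. This proves the last claim.

By \eqref{FH1}, $\dot\mu=\langle\dot u,X\rangle=2\lambda p$ and $\frac d{dt}(\lambda\mu)=\langle\dot v,Y\rangle=3\mu Y_2$. Thus $\mu'=2p\mu$ and $\lambda'=(p+wz)\lambda$. Differentiating $p=u_1/\mu$ we get $p'=2-3q^2-2p^2=-Q$. Next,
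\[
\langle\dot n,X\rangle=-\frac{\langle n,\dot u\rangle}\mu=-\frac{2w}q,\qquad
\langle\dot n,Y\rangle=-\frac{\langle n,\dot v\rangle}{\lambda\mu}=-z,
\]
so that $n'=-2wX-qzY$. The component along $e_1$ is the equation for $w$. The component along $e_2$ is $n_2'=\lambda(2w-pz-\frac13wz^2)$, and together with the formula for $\lambda'$ it gives the equation for $z$.
\end{proof}

We now study \eqref{sys} for its own sake. It implies $(\sigma+w^2)'=2(p-wz)(\sigma+w^2)$, so the region $\sigma+w^2>0$ is invariant. We only consider solutions in this region, and we set $q=\sqrt{\sigma+w^2}$. Then
\begin{equation}\label{qeq}
q'=q(p-wz),\qquad Q=q^2+2w^2>0 .
\end{equation}
In particular $p$ is strictly decreasing and can serve as the independent variable; ``later'' always means ``for smaller $p$''. The set $w=z=0$ is also invariant, so a solution that starts outside it never meets it. Define
\begin{equation}\label{hk}
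k=\frac wq,\qquad h=pk-\frac{\sigma z}{3q},\qquad \ell=h-2pk,\qquad m=\frac3{1+2k^2}.
\end{equation}
Expanding the squares, one finds
\begin{equation}\label{hk2}
1-k^2=\frac\sigma{q^2},\qquad 1-h^2=\frac{\sigma N}{q^2}.
\end{equation}
Hence on $\cU=\{|p|<1,\ N>0\}$ we can introduce $x,\chi,\phi$ by
\[
p=-\tanh x,\qquad h=\tanh\chi,\qquad k=\tanh\phi .
\]
This is a diffeomorphism of $\cU$ onto $\bR^3$, with inverse given by $w=\sqrt\sigma\sinh\phi$, $q=\sqrt\sigma\cosh\phi$ and
\begin{equation}\label{zhk}
\sigma z=3q(pk-h).
\end{equation}

\begin{lem}\label{planar}
On $\cU$ we have $x'=Q/\sigma=(1+2k^2)/(1-k^2)$, and \eqref{sys} becomes
\begin{equation}\label{osc}
\chi_x=-mk,\qquad \phi_x=m\ell .
\end{equation}
\end{lem}

\begin{proof}
The formula for $x'$ follows from $p'=-\sigma x'$. By \eqref{sys} and \eqref{qeq}, $k'=-3pk-\sigma z/q=3\ell$. Moreover $3qh=3pw-\sigma z$ and
\[
(3pw-\sigma z)'=-3w(2+\sigma+3w^2)-pz(\sigma+9w^2)+2\sigma wz^2 .
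\]
Subtracting $3q'h=(p-wz)(3pw-\sigma z)$ we get $3qh'=-9wN$. By \eqref{hk2}, this gives $\chi'=-3k/(1-k^2)$, while $\phi'=3\ell/(1-k^2)$. It remains to divide by $x'$.
\end{proof}

The right hand sides of \eqref{osc} are bounded, so every solution of \eqref{osc} is defined on all of $\bR$. For $(\chi,\phi)\neq(0,0)$ we define a radius and an angle by
\[
R=\cosh\chi\cosh\phi,\qquad \theta=\arg(\sinh\chi+i\sinh\phi).
\]
Their differentials are
\begin{equation}\label{polar}
d\log R=h\,d\chi+k\,d\phi,\qquad
d\theta=\frac{R\,(h\,d\phi-k\,d\chi)}{\sinh^2\chi+\sinh^2\phi}.
\end{equation}
Along a non-zero solution of \eqref{osc} we have $h\phi_x-k\chi_x=m\Delta$, where
\[
\Delta=h\ell+k^2=h^2-2phk+k^2
\]
is positive because $|p|<1$. Hence $\theta$ is a strictly increasing function of $x$.

\subsection{The solutions issuing from a singular orbit}
The next lemma describes the two families of \cite[Thms.~4.4, 4.5]{FH} in our variables.

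\begin{lem}\label{fam}
There are two families $\Gamma_{2,c}$ and $\Gamma_{3,c}$, $c>0$, of solutions of \eqref{sys} with the following properties.

\noindent{\rm(1)} $\Gamma_{2,c}$ is defined for large $p$. With $s=1/p$, the functions $q$, $w/p$, $z$ are analytic in $(s,c)$ near $s=0$, and
\begin{equation}\label{exp2}
\begin{gathered}
q=c+O(p^{-2}),\qquad w=p+\frac{c^2-1}{2p}+O(p^{-3}),\\
z=1+\frac{c^2-1}{6p^2}+O(p^{-4}).
\end{gathered}
\end{equation}

\noindent{\rm(2)} $\Gamma_{3,c}$ is defined for $p<1$ close to $1$, lies in $\cU$ and has $\chi>0$ there. With $s=\sqrt\sigma$, the functions $\Lambda=s\cosh\chi$ and $k$ are analytic in $(s,c)$ near $s=0$, and $(\Lambda,k)=(c,\frac12)$ at $s=0$.

\noindent{\rm(3)} If $(\lambda,u,v)$ is normalized as in Proposition \ref{FHprop}\,{\rm(3)}, with an orbit $S^j$ at $t=0$, then for small $t$ the associated solution of \eqref{sys} is $\Gamma_{j,c}$, for some $c>0$.
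\end{lem}

\begin{proof}
(1) For $p,w>0$ put $r=w/p=\sqrt{1+s^2(q^2-1)}$. In the unknowns $q,z$, the system \eqref{sys} is equivalent to
\[
s\,q_s=\frac{q(1-rz)}{s^2q^2+2r^2},\qquad
s\,z_s=\frac{6r-4z-2rz^2}{s^2q^2+2r^2}.
\]
At $s=0$, $(q,z)=(c,1)$ the right hand sides vanish, and their Jacobian in $(q,z)$ is triangular with eigenvalues $0,-4$. We define $\Gamma_{2,c}$ by Lemma \ref{sing}. The equations are invariant under $s\mapsto-s$, so the solution is even, by uniqueness. If $z=1+z_2s^2+O(s^4)$, the second equation gives $2z_2=c^2-1-4z_2$, and \eqref{exp2} follows.

(2) Here $s_x=ps$. For $p,\chi>0$, the system \eqref{osc} is therefore equivalent to
\[
s\,\Lambda_s=\Lambda\Big(1-\frac{mhk}p\Big),\qquad
s\,k_s=m(1-k^2)\Big(\frac hp-2k\Big),
\]
with $p=\sqrt{1-s^2}$ and $h=\sqrt{1-s^2/\Lambda^2}$. At $s=0$, $(\Lambda,k)=(c,\frac12)$ the right hand sides vanish, and the Jacobian is triangular with eigenvalues $0,-3$. We define $\Gamma_{3,c}$ by Lemma \ref{sing}.

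(3) By \eqref{qeq}, $wz=p-\dot q$. Let $j=2$. By \eqref{end2}, the functions $q$ and $tp$ are smooth and positive at $t=0$; put $c=q(0)$. The function $v_2=\frac13\lambda\frac d{dt}(\lambda\mu)$ is asymptotic to a positive multiple of $t^2$, while $u_2v_0=O(t^4)$. So $w>0$ for small $t$. From $w^2=p^2+q^2-1$ we get $w=p+O(t)$, and then $z=1+O(t)$. Thus $(q,z)=(c,1)+O(s)$, and the uniqueness in Lemma \ref{sing} applies.

Let $j=3$. By \eqref{end3}, $p=1+O(t^2)$, $q=2t+O(t^3)$ and $z=-1/t+O(t)$. Hence $w=t+O(t^3)$ and $\sigma=q^2-w^2=3t^2+O(t^4)$. Since $N=q^2/\lambda^2>0$, the solution lies in $\cU$ for small $t$. It has $k=\frac12+O(t^2)$ and $h=1+O(t^2)$, and \eqref{hk2} gives $\Lambda=\lambda=c+O(t^2)$. Again Lemma \ref{sing} applies.
\end{proof}

To bound the angle we use the polynomial
\[
F=6pw+(1-3p^2)z .
\]

\begin{lem}\label{barrier}
Suppose that a solution of \eqref{sys} has $z>0$ and $F>0$ at a point with $p>0$. Then $z>0$ at all later points with $p\geq0$.
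\end{lem}

\begin{proof}
From \eqref{sys} one computes
\begin{equation}\label{Feq}
F'=-(4p+2wz)F+6w^2(4pz-3w).
\end{equation}
For $p>0$ we substitute $6w=(F-(1-3p^2)z)/p$ in the first term of $z'$ and in the factor $4pz-3w$. This gives
\[
z'=-\Big(\frac{1+p^2}p+2wz\Big)z+\frac1p\,F,
\]
\[
F'=\frac{3w^2(1+5p^2)}p\,z-\Big(4p+2wz+\frac{3w^2}p\Big)F .
\]
By Lemma \ref{pos}, $z$ and $F$ stay positive as long as $p>0$. At $p=0$ they coincide. If they vanished there, we would have both $z'=6w\leq0$ and, by \eqref{Feq}, $F'=-18w^3\leq0$. Then $w=z=0$, which is impossible.
\end{proof}

\begin{lem}\label{range}
Each $\Gamma_{j,c}$ extends to all $p\in\,]-1,1[$, where it is a non-zero solution of \eqref{osc} with $\chi,\phi>0$ for $x$ near $-\infty$. Choose $\theta$ continuously, with $0<\theta<\pi/2$ for such $x$, and let $R_j(c)$, $\theta_j(c)$ be the values of $R$, $\theta$ at $x=0$. Then
\begin{equation}\label{bounds}
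\frac\pi2<\theta_2(c)<\frac{3\pi}2,\qquad 0<\theta_3(c)<\frac{3\pi}2 .
\end{equation}
Moreover, along $\Gamma_{2,c}$ we have $z>0$ for $p\geq0$ and $w>0$ for $p\geq1$.
\end{lem}

\begin{proof}
For $j=3$ the first claim is clear, since the solutions of \eqref{osc} are global. Let $j=2$. For large $p$ we have $z\sim1$ and $F\sim3p^2$, so $z>0$ as long as $p\geq0$, by Lemma \ref{barrier}. As long as $p\geq1$ we have $w^2\geq q^2>0$, hence $w>0$ and $w'\leq-2w$. We also have $z<\sqrt3$, because $z'=-4pz<0$ when $z=\sqrt3$. So the solution is bounded in forward time while $p\geq1$. If $p$ never became smaller than $1$, the solution would exist for all large $\tau$ and $w$ would tend to $0$. Then \eqref{qeq} would give $q'\geq q/2$ for large $\tau$, contradicting $0<q\leq w$.

The solution therefore crosses $p=1$. At that point $N>0$ and $h=k=1$. So it enters $\cU$ with $\chi,\phi>0$, and continues as a global solution of \eqref{osc}.

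Since $\theta$ increases, $\theta_j(c)>0$. For $j=2$ we have $h=-z/(3q)<0$ at $x=0$, so that $\theta_2(c)>\pi/2$.

Suppose finally that $\theta_j(c)\geq3\pi/2$. Then there are $x_1<x_2\leq0$ with $\theta(x_1)=\pi$ and $\theta(x_2)=3\pi/2$. By \eqref{zhk}, $z(x_1)>0\geq z(x_2)$. For $j=2$ this has already been excluded. For $j=3$, $pk-h$ tends to $-\frac12$ as $x\to-\infty$. So $z$ is negative at first and has a first zero $x_0<x_1$. There $z'=6w\geq0$ and $w\neq0$, hence $z'>0$ and $F=6pw>0$. Thus $z$ and $F$ are positive just after $x_0$, and Lemma \ref{barrier} gives $z(x_2)>0$, a contradiction.
\end{proof}

\subsection{Monotonicity}
The solutions $\Gamma_{j,c}$ depend analytically on $(p,c)$. We denote by $\delta$ the derivative with respect to $c$ \emph{at fixed $p$}. For $|p|<1$ we put
\[
\xi=\delta\chi,\qquad \zeta=\delta\phi,\qquad A=\ell\xi+k\zeta,\qquad B=k\xi-h\zeta .
\]
By \eqref{polar}, $B$ is a positive multiple of $-\delta\theta$, and $A=\delta\log R$ at $x=0$. The next lemma shows that the cone $A,B>0$ is preserved. The two after it show that both families enter this cone before $x=0$.

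\begin{lem}\label{cone}
We have
\begin{equation}\label{Aeq}
A_x=-2pm(1-k^2)A+2\sigma k\xi .
\end{equation}
If $A$ and $B$ are positive at some $x_o$, they are positive for all $x\geq x_o$.
\end{lem}

\begin{proof}
Put $e=1-k^2$ and $\nu=4ke/(1+2k^2)$, so that $\delta k=e\zeta$, $\delta h=(1-h^2)\xi$ and $\delta m=-m\nu\zeta$. The linearization of \eqref{osc} is
\[
\xi_x=m(k\nu-e)\zeta,\qquad \zeta_x=m(1-h^2)\xi-m(\nu\ell+2pe)\zeta .
\]
Since $p_x=-\sigma$, we also have
\[
h_x=-mk(1-h^2),\qquad k_x=me\ell,\qquad \ell_x=-mk(1-h^2)-2pme\ell+2\sigma k .
\]
Substituting these into the derivatives of $A$ and $B$, we obtain \eqref{Aeq} and
\begin{equation}\label{Beq}
B_x=-2pmeB+m(h^2-k^2)(h\xi-k\zeta)+m\nu\Delta\,\zeta .
\end{equation}
Now $\xi=(hA+kB)/\Delta$ and $\zeta=(kA-\ell B)/\Delta$, so \eqref{Aeq} and \eqref{Beq} form a linear system for $(A,B)$. The coefficient of $B$ in $A_x$ and the coefficient of $A$ in $B_x$ are, respectively,
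\[
\frac{2\sigma k^2}\Delta\qquad\text{and}\qquad
m\left(\frac{(h^2-k^2)^2}\Delta+\frac{4k^2(1-k^2)}{1+2k^2}\right).
\]
Both are non-negative, and Lemma \ref{pos} applies.
\end{proof}

\begin{lem}\label{enter3}
Along $\Gamma_{3,c}$, the functions $A$ and $B$ are positive at some $x_o<0$.
\end{lem}

\begin{proof}
We have $h\xi=\delta\Lambda/\Lambda$ and $\zeta=\delta k/(1-k^2)$. By Lemma \ref{fam}\,(2), as $x\to-\infty$,
\[
h\to1,\qquad k\to\tfrac12,\qquad \ell\to0,\qquad \xi\to1/c,\qquad \zeta\to0 .
\]
So $A\to0$ and $B\to1/(2c)$. Choose $x_o<0$ such that $k,\xi,B$ are positive on $]-\infty,x_o]$. By \eqref{Aeq}, the function
\[
A(x)\exp\Big(-\int_x^{x_o}2pm(1-k^2)\Big)
\]
is strictly increasing on this half-line. It tends to $0$ at $-\infty$, because the exponential is at most $1$. Hence $A(x_o)>0$.
\end{proof}

\begin{lem}\label{enter2}
Along $\Gamma_{2,c}$, the functions $A$ and $B$ are positive at some $x_o<0$.
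\end{lem}

\begin{proof}
By Lemma \ref{range} and \eqref{hk}, $h>0$ for $p\geq1$ and $h<0$ at $p=0$. Let $p_o\in\,]0,1[$ be the largest zero of $h$, and let $I=[p_o,\infty[$. On $I$ we have $h\geq0$ and $z,N>0$. We also have $w>0$ on $I$, because $3pw=3qh+\sigma z>0$ for $p_o\leq p<1$. We shall prove that $A,B>0$ at $p_o$.

Put $\kappa=w/z>0$ and $P=2\sigma-3p\kappa+9\kappa^2$. From \eqref{sys},
\begin{equation}\label{wkappa}
w'=-w\Big(2p+\frac{q^2}\kappa\Big),\qquad
\kappa'=2p\kappa-6\kappa^2-\sigma+w^2=\frac{Q-2P}3 ,
\end{equation}
and therefore
\[
P'=(4p+3\kappa)Q+(18\kappa-3p)\kappa'=(2p-12\kappa)P+3(p+3\kappa)Q .
\]
By \eqref{exp2}, $\kappa=p+\frac{c^2-1}{3p}+O(p^{-3})$, so that $P\sim4p^2$ as $p\to\infty$. Lemma \ref{pos}\,(1) shows that $P>0$ on $I$.

Since $\delta$ commutes with $d/dp$, we have $(\delta f)'=Q\,\delta(f'/Q)$ for every function $f$. So \eqref{wkappa} gives
\[
(\delta w)'=\alpha\,\delta w+\frac{wq^2}{\kappa^2}\,\delta\kappa,\qquad
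(\delta\kappa)'=\frac{4wP}Q\,\delta w+(2p-12\kappa)\,\delta\kappa
\]
for some continuous $\alpha$. By analyticity, the expansions above may be differentiated in $c$, and they yield $\delta w\sim c/p$ and $\delta\kappa\sim2c/(3p)$. By Lemma \ref{pos}\,(2), $\delta w$ and $\delta\kappa$ are positive on $I$.

Next, $\delta k=\sigma\,\delta w/q^3$ and $h=k\big(p-\frac\sigma{3\kappa}\big)$. Using \eqref{hk2} we find, for $p_o\leq p<1$,
\begin{equation}\label{xizeta}
\xi=\frac1N\Big(\frac hw\,\delta w+\frac{wq}{3\kappa^2}\,\delta\kappa\Big),\qquad
\zeta=\frac{\delta w}q .
\end{equation}
The right hand sides are analytic on the whole of $I$, and we use them to extend $\xi$, $\zeta$ and $A=\ell\xi+k\zeta$ to $I$. Then $\xi>0$ on $I$. In particular $B=k\xi>0$ at $p_o$.

Multiplying \eqref{Aeq} by $x'$ we get
\[
A'=-6pA+2Qk\xi
\]
for $p_o\leq p<1$. Both sides are analytic in $p$, so this identity holds on all of $I$, and hence $A'\geq-6pA$ on $I$. Finally, as $p\to\infty$,
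\[
k\sim\frac pc,\quad h\sim\frac{4p^2}{3c},\quad \ell\sim-\frac{2p^2}{3c},\quad
N\sim\frac{16p^2}9,\quad \xi\sim\frac3{4p^2},\quad \zeta\sim\frac1p .
\]
Thus $A\to-\frac1{2c}+\frac1c>0$. By Lemma \ref{pos}\,(1), $A>0$ on $I$.
\end{proof}

By Lemmas \ref{cone}--\ref{enter2}, $A$ and $B$ are positive at $x=0$, for both families and for every $c>0$. We have proved the following.

\begin{prop}\label{mono}
For $j=2,3$, the function $R_j$ is strictly increasing and the function $\theta_j$ is strictly decreasing on $]0,\infty[$.
\end{prop}

\subsection{The matching conditions}
Let $M$ be as in Theorem \ref{T1}, described as in Proposition \ref{FHprop}. Let $S^i$ and $S^j$ be the singular orbits at $t=0$ and $t=T$; by \eqref{S2} we may assume $i\leq j$. On the variables $(p,w,z)$, the substitutions \eqref{S1} and \eqref{S2} act respectively as
\[
(p,w,z)\mapsto(p,-w,-z),\qquad (p,w,z)\mapsto(-p,w,-z).
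\]
By Lemma \ref{fam}\,(3), after applying \eqref{S1} if necessary, the solution of \eqref{sys} given by $M$ is $\Gamma_{i,c}$ for some $c>0$. Applying \eqref{S2}, followed by \eqref{S1} if necessary, we turn it into $\Gamma_{j,d}$ for some $d>0$.

In particular, $p$ is positive near $t=0$ and negative near $t=T$, so it vanishes at exactly one point. There $h=-z/(3q)$ and $k=w/q$. So if $(\chi,\phi)$ is the value of $\Gamma_{i,c}$ at $x=0$, the value of $\Gamma_{j,d}$ at $x=0$ is $\pm(-\chi,\phi)$. It follows that
\begin{equation}\label{match}
R_i(c)=R_j(d),\qquad \theta_i(c)+\theta_j(d)=a\pi\quad\text{for some }a\in\bZ .
\end{equation}
By \eqref{bounds}, $a\in\{1,2\}$, and $a=2$ when $i=j=2$. The triple $(i,j,a)$ is therefore one of
\begin{equation}\label{five}
(2,2,2),\qquad(2,3,1),\qquad(2,3,2),\qquad(3,3,1),\qquad(3,3,2).
\end{equation}

We claim that, for a given triple, \eqref{match} has at most one solution $(c,d)$. Let $(\tilde c,\tilde d)$ be another one, with $c\leq\tilde c$. We use Proposition \ref{mono}. If $c=\tilde c$, the first equation gives $d=\tilde d$. If $c<\tilde c$, it gives $d<\tilde d$, and then
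\[
\theta_i(\tilde c)+\theta_j(\tilde d)<\theta_i(c)+\theta_j(d),
\]
which contradicts the second equation. This proves the claim.

On the other hand, the pair $(i,c)$ determines $M$. Indeed, by Lemma \ref{poly}, the maximal solution $\Gamma_{i,c}$ determines $(\lambda,u,v)$ as functions of $p$. It also determines $t$, because $dt=-q\,dp/Q$ and $t\to0$ at the initial end. Finally, $T$ is the first positive time at which $\mu$ tends to $0$. As observed in \S\ref{prelim1}, these data determine $M$ up to isomorphism.

So two manifolds with the same triple in \eqref{five} are isomorphic, and there are at most five isomorphism classes. The homogeneous $S^6$, $S^3\times S^3$ and $\bC P^3$ admit isometric actions of cohomogeneity one (\cite[\S2.2]{PS1}). By the Main Theorem of \cite{FH}, there are also inhomogeneous NK structures of cohomogeneity one on $S^6$ and on $S^3\times S^3$. These five NK manifolds are pairwise non-isometric, and so they exhaust the list. \qed

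\section{Proof of Theorem \ref{T2}}

Each of the six manifolds in the statement has an almost effective isometric action of $\SU_2\times\SU_2$ or $\SU_3$, so its isometry group has dimension at least six.

Conversely, let $M$ be a compact, simply connected, strict NK $6$-manifold, and let $G$ now denote the identity component of its isometry group. Assume that $\dim G\geq5$. As in \S\ref{prelim1}, either $M$ is the standard $S^6$ or $G$ preserves $J$, and we may assume the latter. We claim that the cohomogeneity is at most one. (For cohomogeneity two this is also contained in \cite{Ma}.)

Suppose that a principal orbit $G\cdot y$ has codimension at least two. Then the isotropy subgroup $G_y$ has positive dimension. It acts faithfully on $T_yM$ and preserves $g$, $J$ and $d\omega$, so it is a non-trivial subgroup of $\SU_3$. An element of $\SU_3$ that fixes a complex $2$-plane pointwise is the identity. Hence the fixed space of $G_y$ is a complex subspace of complex dimension at most one. It contains the normal space of the orbit, because the orbit is principal. So the normal space is a complex line, and $G\cdot y$ is a $4$-dimensional almost complex submanifold. By \cite[Lemma~2.2]{PS1}, a compact strict NK $6$-manifold has no such submanifold. This proves the claim.

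If $G$ is transitive, $M$ is one of the four homogeneous examples, by \cite{B}. Otherwise Theorem \ref{T1} applies. \qed

\end{document}
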